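\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\RHB}{R_{\mathrm{HB}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Gaussian Gray--Wyner and Heegard--Berger Problems with Side Information: Approximable to $O(d)$ Bits, Uncomputable to $o(d)$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gray--Wyner model with two receivers when the sources and the side information are jointly Gaussian vectors and the distortion is mean squared error. No ordering of the side information is assumed. For a source of dimension $d$, we give a single-letter log-determinant description of the whole rate region that is accurate to $3d/2$ bits. Our main result is that the order of this error cannot be improved by any computable characterization. Even without private links, which is the vector Gaussian Heegard--Berger problem, no algorithm approximates the optimal rate to within a computable $o(d)$ number of bits. Moreover, for every $k$ the $k$-letter Heegard--Berger bound, with arbitrary auxiliary variables, fails to be tight for some Gaussian source. The proof analyzes the problem when the side information is weak. A scheme whose common description is a rotation of the time axis, and a matching converse, reduce the rate to a matrix optimization that encodes nonlocal games. The same scheme beats all jointly Gaussian test channels already for two independent scalar sources.
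\end{abstract}

\section{Introduction}

In the network of Gray and Wyner \cite{GW}, an encoder describes a pair of sources $(S_1,S_2)$ over one common link and two private links, and Receiver $j$ reproduces $S_j$. Suppose that Receiver $j$ also observes side information $Y_j$ that the encoder does not see. When the private links are removed, this is the problem of Heegard and Berger \cite{HB}. Benammar and Zaidi \cite{BZ} found the rate-distortion region for arbitrary side information when both receivers recover $S_2$ losslessly and one of them also reproduces $S_1$. They pointed to the general model as the goal, and to the Heegard--Berger problem as the obstacle.

Jointly Gaussian sources with squared error are a natural place to look for a complete answer. For a single scalar source the side information is always stochastically degraded, and the Heegard--Berger function is known \cite{HB,TD}. For vector sources it need not be degraded. Unal and Wagner \cite{UW} posed the two-receiver vector Gaussian problem and solved several classes of instances, in each of which Gaussian test channels are optimal. This suggests that the general answer is a finite-dimensional log-determinant program. We show that it is not, and we determine how close such a program can come.

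\subsection{Main Contributions}

Our main result, Theorem~\ref{th-main}, states that the two-receiver quadratic Gaussian Heegard--Berger function is uncomputable, even to within $o(d)$ bits for a source of dimension $d$. It also states that no finite-letter version of the Heegard--Berger bound is tight. Theorem~\ref{th-gap} is the positive counterpart. It describes the Gaussian Gray--Wyner region with arbitrary side information to within $3/2$ bits per dimension, uniformly in the covariances and distortion levels.

Two tools lead to the main result. The first is a coding scheme that lets the encoder treat the source as if it had any covariance across time, provided that the time average of this covariance is correct (Proposition~\ref{prop-inner}). The second is a converse showing that this scheme is asymptotically optimal for a family of instances with weak side information (Theorem~\ref{th-weak}). The error in the converse is uniform in the blocklength.

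\subsection{Related Work}

The standard upper bound for two receivers is due to Heegard and Berger \cite{HB}; see also Timo, Chan and Grant \cite{TCG}. Shayevitz and Wigger \cite{SW} extended it to the Gray--Wyner model, with the double binning that appears in Tian and Diggavi \cite{TD}. The Heegard--Berger bound is tight for degraded side information \cite{HB}, for products of oppositely degraded sources \cite{Wat}, and for degraded reconstruction sets \cite{BZ}.

The work closest to ours is that of Unal and Wagner \cite{UW}. Their optimality results concern receivers that both reproduce the whole source, under componentwise, scaled-identity or trace constraints at low enough distortion. For the Gaussian Gray--Wyner network without side information, see Sula and Gastpar \cite{SG}. Our Theorem~\ref{th-gap} combines an enhancement of the side information, as in \cite{UW}, with half-bit estimates of the kind used by Zamir \cite{Zam}. Its sum-rate constraint is a Gaussian analogue of Sun and Jafar's formula for linear computation broadcast \cite{SJ}.

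Undecidability is known for network coding \cite{Li} and for membership in the closure of the entropic cone \cite{Yas}. There the number of terminals or variables grows with the instance, whereas our network is fixed. Our source of undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}, which has also been applied to quantum channel capacities \cite{BMZ}. Huang, Liu and Liu \cite{HLL} recently showed that Marton's inner bound, a channel-coding counterpart of the Heegard--Berger bound, is not tight for discrete channels.

\subsection{Outline and Notation}

Section~\ref{sec-setup} defines the model and Section~\ref{sec-main} states the main results. Section~\ref{sec-weak} treats weak side information and a scalar example. The remaining sections contain the proofs.

Logarithms are natural. We write $|\cdot|$ for the Euclidean and Frobenius norms, $\|\cdot\|$ for the operator norm, and $\|\xi\|_2=(\E|\xi|^2)^{1/2}$. The positive part of a number or symmetric matrix $M$ is $M_+$. For $j\in\{1,2\}$ we put $\bar\jmath=3-j$.

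A block of $n$ letters from $\mathbb R^p$ is a vector in $\mathbb R^p\otimes\mathbb R^n$. A $p\times p$ matrix $M$ acts on it as $M\otimes I_n$, and we use the same symbol for both. A $pn\times pn$ matrix $K$ consists of $n\times n$ blocks $K_{vw}$. Its \emph{time average} $\tau(K)$ is the $p\times p$ matrix with entries $\frac1n\tr K_{vw}$. For $p=1$ this is the normalized trace.

\section{Problem Setup and Formal Definitions}\label{sec-setup}

An \emph{instance} consists of zero-mean jointly Gaussian vectors $(S_1,S_2,Y_1,Y_2)$ with positive definite covariance, together with numbers $D_1,D_2>0$. It is \emph{rational} if the covariance and the $D_j$ are rational. We write $S=(S_1,S_2)$, $d=\dim S$ and $P=\Cov(S)$. The letters are i.i.d.\ in time.

\begin{definition}
A code of blocklength $n$ and rates $(R_0,R_1,R_2)$ maps $S^n$ to messages $M_0,M_1,M_2$, where $M_i$ takes at most $e^{nR_i}$ values. Receiver $j$ computes $\hat S_j^n$ from $(M_0,M_j,Y_j^n)$, and we require $\E|S_j^n-\hat S_j^n|^2\le nD_j$. The rate region $\mc R$ is the closure of the set of rates of such codes. The Heegard--Berger function is $\RHB=\min\{R_0:(R_0,0,0)\in\mc R\}$.
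\end{definition}

\begin{definition}
The $k$-letter Heegard--Berger bound is
\begin{equation}\label{eq-HB}
R^{(k)}=\frac1k\inf\Big\{\max_{j}I(S^k;U_0|Y_j^k)+\sum_{j=1}^2I(S^k;U_j|U_0,Y_j^k)\Big\}.
\end{equation}
The infimum is over all $(U_0,U_1,U_2)$, with values in standard Borel spaces, that are conditionally independent of $(Y_1^k,Y_2^k)$ given $S^k$ and satisfy $\E|S_j^k-\E[S_j^k|U_0,U_j,Y_j^k]|^2\le kD_j$ for $j=1,2$.
\end{definition}

Taking $U_0$ to be the message of a code, and $U_1,U_2$ constant, shows that
\begin{equation}\label{eq-multi}
\RHB\ge\inf_kR^{(k)}.
\end{equation}

\section{The Gaussian Gray--Wyner Model with Side Information}\label{sec-main}

\begin{theorem}\label{th-main}
The following statements hold, even for instances in which $S_1$ and $S_2$ are independent.
\begin{enumerate}
\item Let $e(d)$ be a computable positive function with $e(d)/d\to0$. No algorithm, given a rational instance, outputs a number within $e(d)$ of $\RHB$.
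\item No algorithm, given a rational instance, enumerates lower bounds on $\RHB$ whose supremum is $\RHB$.
\item For every $k$ there is a rational instance with $\RHB<R^{(k)}$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Outline of Proof:} Theorem~\ref{th-weak} shows that, for suitable weak side information, a second-order term of $\RHB$ is the minimum of a quadratic function of two positive semidefinite matrices. The size of these matrices grows with the blocklength. We choose the quadratic function so that its minimizers are close to families of projections, and so that its minimum reveals whether a given nonlocal game has a perfect strategy. The full proof is in Section~\ref{sec-proof-main}.

\medskip
We now state the approximation. Put $\Sigma_j=\Cov(S|Y_j)$. Let $\mc O$ be the set of nonnegative triples $(R_0,R_1,R_2)$ for which there are matrices $0\prec\Delta_j\preceq\Sigma_j$ such that, for $j=1,2$, the $S_j$-block of $\Delta_j$ has trace at most $D_j$ and
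\begin{subequations}\label{eq-O}
\begin{align}
R_0+R_j&\ge\rho_j:=\tfrac12\log\frac{\det\Sigma_j}{\det\Delta_j},\\
R_0+R_1+R_2&\ge\rho_1+\rho_2-\tfrac12\log\frac{\det(\Sigma_{\bar\jmath}+\Delta_j)}{\det(\Delta_1+\Delta_2)}.
\end{align}
\end{subequations}

\begin{theorem}\label{th-gap}
Let $\gamma=\frac d2\log2$, which is $d/2$ bits. For every instance,
\[
\mc R+(\gamma,0,0)\subseteq\mc O\qquad\text{and}\qquad\mc O+(2\gamma,0,0)\subseteq\mc R .
\]
In particular, there is an algorithm that computes $\RHB$ to within $d$ bits for every rational instance.
\end{theorem}

\noindent\textbf{Proof:} See Section~\ref{sec-proof-gap}.

\begin{remark}
Theorem~\ref{th-main} excludes every exact characterization of $\mc R$ or $\RHB$ that can be evaluated numerically. This includes log-determinant programs with semialgebraic constraints and any computable number of matrix variables. The dimension $d$ is part of the input. We do not settle whether $\RHB$ is computable for each fixed $d$.
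\end{remark}

All our direct parts come from one inner bound, proved in Section~\ref{sec-direct}.

\begin{proposition}\label{prop-inner}
Let $n\ge1$ and let $\tilde S\in\mathbb R^{dn}$ be zero-mean Gaussian with covariance $\tilde\Sigma\succ0$, where $\tau(\tilde\Sigma)=P$. Let $\tilde Y_j$ be the output of $n$ uses of the channel from $S$ to $Y_j$ with input $\tilde S$. Let $(U_0,U_1,U_2)$ be jointly Gaussian with $\tilde S$ and conditionally independent of $(\tilde Y_1,\tilde Y_2)$ given $\tilde S$. Suppose that $\E|\tilde S_j-\E[\tilde S_j|U_0,U_j,\tilde Y_j]|^2\le nD_j$, and put
\[
I_{0,j}=h(S|Y_j)-\tfrac1nh(\tilde S|U_0,\tilde Y_j),\qquad I_j=\tfrac1nI(\tilde S;U_j|U_0,\tilde Y_j).
\]
Then $\mc R$ contains all nonnegative triples with
\[
R_0+R_j\ge I_{0,j}+I_j\quad(j=1,2),\qquad R_0+R_1+R_2\ge\max_jI_{0,j}+I_1+I_2.
\]
\end{proposition}

\begin{remark}
For $n=1$ this is the region of \cite[Theorem 2]{SW} with Gaussian auxiliaries. A jointly Gaussian description can only reduce the covariance of the source. In Proposition~\ref{prop-inner}, $\tilde\Sigma$ may exceed $P\otimes I_n$ in some directions. This freedom plays the role that power control plays in channel coding.
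\end{remark}

\section{The Heegard--Berger Problem with Weak Side Information}\label{sec-weak}

\subsection{Rate-Distortion Function}

Fix $p\times p$ matrices $B\succeq I$ and $C$, and symmetric $p\times p$ matrices $a$ and $b$. For $pn\times pn$ matrices $K,L\succeq0$ define
\begin{align}
Q(K,L)&=\tr(BK^2)+2\tr(KCLC^T)+\tr(L^2),\\
\omega_n&=\frac1n\min_{K,L\succeq0}\big\{Q(K,L)-2\tr(aK)-2\tr(bL)\big\}.\label{eq-omega}
\end{align}

We attach to $B$ and $C$ a family of instances. Its parameters are $p\times p$ matrices $P_x,P_y\succ0$, numbers $r_1,r_2\ge0$, and a small $\alpha>0$. Put
\[
\eps=\alpha^3,\qquad\sigma=\alpha^4,\qquad\lambda=\lambda_1=\alpha,\qquad\lambda_2=1-\lambda .
\]
For $0\le u\le1$ let
\begin{equation}\label{eq-path}
A(u)=\begin{pmatrix}\alpha I-\frac{\eps^2}{2\alpha}u(1-u)B&\eps uC\\ \eps uC^T&(\sigma+\eps u)I\end{pmatrix},
\end{equation}
and set
\begin{equation}\label{eq-A}
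A_0=A(0),\qquad A_2=A(1),\qquad A_1=A_0-\frac{\lambda}{1-\lambda}\big(A'(0)-0\oplus\eps I\big).
\end{equation}
These matrices are positive definite for small $\alpha$. Note that $A_0$ has the same upper diagonal block as $A_2$ and the same lower diagonal block as $A_1$.

Let $x\sim N(0,P_x)$, $y\sim N(0,P_y)$ and $w_j\sim N(0,\lambda_j\alpha e^{2r_j})$ be independent, and let $X=(x,y)$. For $A\succ0$, let $T_A$ denote $X$ plus independent $N(0,A^{-1})$ noise, and write $T_j=T_{A_j}$. The instance is
\begin{equation}\label{eq-instance}
S_1=(x,w_1),\quad S_2=(y,w_2),\quad Y_j=(T_j,\;w_{\bar\jmath}+z_j),\quad D_j=(p+\lambda_j)\alpha,
\end{equation}
where the $z_j\sim N(0,\alpha^{10})$ are independent noises. The scalars $w_j$ serve only to balance the two terms of the maximum in \eqref{eq-HB}.

Define the single-letter quantities
\begin{align*}
\kappa&=\frac\eps2\tr P_y+\frac{\eps^2}{4\alpha}\tr(BP_x),\\
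R_*&=\sum_{j=1}^2\lambda_j\big(r_j+h(X|T_j)\big)-p\log(2\pi e\alpha)-\lambda\kappa,
\end{align*}
and measure a rate $R$ on the scale
\begin{equation}
\mc N(R)=\frac{4(R-R_*)}{\lambda\eps^2}-2\tr(aP_x)-2\tr(bP_y).
\end{equation}

\begin{theorem}\label{th-weak}
There are $c,\alpha_0>0$, computable from $p$ and from upper bounds on the norms of $B,C,a,b,P_x,P_y$, such that the following holds for the instance \eqref{eq-instance} whenever $\alpha\le\alpha_0$.
\begin{enumerate}
\item For every $n$ and all $r_1,r_2\ge0$,
\[
\mc N(R^{(n)})\ge\omega_n-c\,\alpha^{1/11}.
\]
\item Let $K,L$ be $pn\times pn$ matrices with $2\alpha I\preceq K,L\preceq3I$, $\tau(K)=P_x$ and $\tau(L)=P_y$. There is $s\in[-1,1]$ such that, for all $r_1,r_2\ge0$,
\[
\mc N(\RHB)\le\frac{Q(K,L)-2\tr(aK)-2\tr(bL)}n+c\,\alpha+\frac{4|r_1-r_2-s|}{\lambda\eps^2}.
\]
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof:} See Section~\ref{sec-proof-weak}.

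\subsection{Scalar Example}

The gain from Proposition~\ref{prop-inner} needs neither high dimension nor very weak side information. Let $S_1,S_2,Z_1,Z_2$ be independent $N(0,1)$ variables, let $D_1=D_2=D$, and let
\[
Y_1=\sqrt2\,S_1+S_2+Z_1,\qquad Y_2=S_1-\sqrt2\,S_2+Z_2 .
\]
Let $R_{\mathrm G}$ be the infimum of \eqref{eq-HB} over all $k$ and all auxiliaries that are jointly Gaussian with $S^k$ given a time-sharing variable. That variable is independent of $S^k$ and is part of $U_0$.

\begin{claim}
We have $R_{\mathrm G}\ge\log\frac1{2D}-\frac14\log\frac{25}{16}$, while $\RHB\le\log\frac1{2D}-\frac14\log\frac53+o(1)$ as $D\to0$. Thus Gaussian test channels lose at least $\frac14\log\frac{16}{15}-o(1)$.
\end{claim}

\noindent\textbf{Proof:} In \eqref{eq-HB}, bound the maximum by the average, and use $I(S^k;U_j|U_0,Y_j^k)\ge h(S_j^k|U_0,Y_j^k)-\frac k2\log(2\pi eD)$. This gives the lower bound $\log\frac1{2D}+\Psi/k$, where
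\[
\Psi=\sum_j\big[\tfrac12h(S^k|U_0,Y_j^k)-h(S_{\bar\jmath}^k|S_j^k,U_0,Y_j^k)\big].
\]
Fix the time-sharing variable and write $\Cov(S^k|U_0)^{-1}=\left(\begin{smallmatrix}G_1&N\\N^T&G_2\end{smallmatrix}\right)\succeq I$. Put $V_j=(G_j+I)^{-1}$, so that $0\preceq V_j\preceq\frac12I$. Taking Schur complements gives $\Psi=-\frac14\log(\det F_1\det F_2)$, with the positive definite matrices
\begin{align*}
F_1&=I+V_1-V_1^{1/2}(N+\sqrt2I)V_2(N+\sqrt2I)^TV_1^{1/2},\\
F_2&=I+V_2-V_2^{1/2}(N-\sqrt2I)^TV_1(N-\sqrt2I)V_2^{1/2}.
\end{align*}
The mean of their $2k$ eigenvalues is
\[
1+\tfrac12\tau(V_1+V_2)-2\tau(V_1V_2)-\tau(V_1NV_2N^T)\le\tfrac54,
\]
because $\tau((\frac12I-V_1)(\frac12I-V_2))\ge0$. The inequality of arithmetic and geometric means gives the first bound.

For the second, use Proposition~\ref{prop-inner} with $n=2$ and $U_0$ constant. Take $\tilde S_1$ and $\tilde S_2$ independent, with covariances $\diag(2-2D,2D)$ and $\diag(2D,2-2D)$. For small $D$, take $U_j$ to be $\tilde S_j$ plus Gaussian noise such that $\Cov(\tilde S_j|U_j,\tilde Y_j)=DI$. By symmetry $I_{0,1}=I_{0,2}$, so the rate is $\log\frac1{2D}+\Psi/2$, with $\Psi$ computed for $\tilde S$. Here $N=0$, $V_1\to\diag(\frac23,0)$ and $V_2\to\diag(0,\frac23)$. Hence $\det F_j\to\frac53$. \qed

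\section{Proof of Theorem~\ref{th-weak}}\label{sec-proof-weak}

In this section, constants in $O(\cdot)$ are computable from the data listed in the theorem. They do not depend on $n$, $\alpha$, $r_j$ or the auxiliaries. We omit the superscript $n$ from blocks of letters.

\subsection{Proof of Converse Part}

The following lemma replaces the posterior covariance under a weak observation by a matrix $K$ whose square is controlled by the posterior mean. It uses posterior replicas, a standard device in Bayesian inference, and a transportation inequality, a tool used for Gaussian converses by Polyanskiy and Wu \cite{PW}.

\begin{lemma}\label{lem-key}
Let $x\in\mathbb R^N$ and $\mc G$ be jointly distributed. Let $Y=\sqrt\alpha Hx+Z$, where $Z$ is standard Gaussian and independent of $(\mc G,x)$, and $H$ is symmetric with $\|H-I\|\le\alpha$. Put
\[
\xi=\alpha^{-1/2}\E[x|\mc G,Y],\qquad\Phi_x=\Cov(x|\mc G,Y),
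\]
and suppose that $\E|x|^2$ and $\E|\xi|^2$ are $O(N)$. Let $L_*$ be a function of $(\mc G,x)$ with $0\preceq L_*\preceq\Lambda I$, where $\Lambda\ge1$, and put $\hat L_*=\E[L_*|\mc G,Y]$. For every positive integer $k\le1/\alpha$ there are random matrices $K,L\succeq0$ such that
\begin{gather}
\E K^2\preceq\E\xi\xi^T,\qquad\E L=\E L_*,\qquad\E|L|^2\le\E|\hat L_*|^2+N\Lambda^2/k,\label{eq-key1}\\
\big|\E\tr\big(a(K-\Phi_x)\big)\big|+\big|\E\tr(KCLC^T)-\E\tr(\Phi_xC\hat L_*C^T)\big|=O\big(\Lambda(k\alpha)^{1/4}N\big).\label{eq-key2}
\end{gather}
\end{lemma}

\noindent\textbf{Proof:} Let $x^1=x,x^2,\dots,x^k$ be conditionally i.i.d.\ given $(\mc G,Y)$. Put $\Xi=(\mc G,x^1,\dots,x^k)$ and $L=\frac1k\sum_iL_*(\mc G,x^i)$. The two statements about $L$ in \eqref{eq-key1} follow from conditional independence.

Conditional independence also gives $I(Y;x^i|\mc G,x^1,\dots,x^{i-1})\le I(Y;x|\mc G)\le\frac\alpha2\E|Hx|^2$. Therefore
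\[
\E D\big(P_{Y|\Xi}\,\|\,N(0,I)\big)=\tfrac\alpha2\E|Hx|^2+I(Y;x^2,\dots,x^k|\mc G,x)=O(\delta^2N),\qquad\delta:=\sqrt{k\alpha}.
\]
Talagrand's inequality \cite{Tal} states that $W_2^2(\nu,N(0,I))\le2D(\nu\|N(0,I))$ for every law $\nu$, where $W_2$ is the quadratic Wasserstein distance. Applied conditionally on $\Xi$, it gives a standard Gaussian vector $\Gamma$, independent of $\Xi$, with $\|Y-\Gamma\|_2=O(\delta\sqrt N)$.

Let $K_0=\E[\xi\Gamma^T|\Xi]$, and take a measurable polar decomposition $K_0=KV$ with $K\succeq0$ and $V$ orthogonal. Since
\[
0\preceq\E[(\xi-K_0\Gamma)(\xi-K_0\Gamma)^T|\Xi]=\E[\xi\xi^T|\Xi]-K^2,
\]
the first statement in \eqref{eq-key1} holds.

We next show that $K$ is close to $K_0$. The function
\[
\psi(\mc G,t)=\log\E\big[\exp(\sqrt\alpha\,t^THx-\tfrac\alpha2|Hx|^2)\,\big|\,\mc G\big]
\]
is convex in $t$, and its gradient at $t=Y$ is $\alpha H\xi$. It is at most $|t|^2/2$ and has an affine lower bound by Jensen's inequality, so $\psi(\mc G,Y)$ is integrable. Given $\Xi$, the vector $V\Gamma$ is standard Gaussian. Hence there is $Y'$ such that $(\Xi,Y')$ has the law of $(\Xi,Y)$ and $\|Y'-V\Gamma\|_2=\|Y-\Gamma\|_2$. By convexity,
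\[
0=\E\psi(\mc G,Y')-\E\psi(\mc G,Y)\ge\alpha\E[\xi^TH(Y'-Y)].
\]
Replace $H,Y',Y$ by $I,V\Gamma,\Gamma$ using the Cauchy--Schwarz inequality. We obtain
\[
\tfrac12\E|K^{1/2}(I-V)|^2=\E\tr(K-K_0)=\E[\xi^T(V\Gamma-\Gamma)]\le O(\delta N).
\]
Also $\E\tr K\le\sqrt N\|K\|_2=O(N)$. Writing $K-K_0=K^{1/2}\cdot K^{1/2}(I-V)$, we find that
\begin{equation}\label{eq-polar}
\big|\E\tr\big(\bar M(K-K_0)\big)\big|=O(\Lambda\sqrt\delta N)
\end{equation}
for every random matrix $\bar M$ with $\|\bar M\|=O(\Lambda)$.

Finally, let $M=M(\mc G,x)$ be either $a$ or $CL_*C^T$, and let $\bar M=\frac1k\sum_iM(\mc G,x^i)$. With $\approx$ denoting equality up to $O(\Lambda\delta N)$,
\begin{align*}
\E\tr(\bar MK_0)&=\E[\Gamma^T\bar M\xi]\approx\E[Y^T\bar M\xi]\overset{(a)}=\E[Y^TM\xi]\approx\E[Z^TM\xi]\\
&\overset{(b)}=\E\tr(M\Phi_xH)\approx\E\tr\big(\E[M|\mc G,Y]\,\Phi_x\big).
\end{align*}
Here $(a)$ holds because the replicas are exchangeable given $(\mc G,Y)$. Step $(b)$ is Gaussian integration by parts given $(\mc G,x)$, since the Jacobian of $\xi$ in $Z$ is $\Phi_xH$. Together with \eqref{eq-polar}, this proves \eqref{eq-key2}. \qed

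\medskip
We now prove the first part of the theorem. Fix auxiliaries that are admissible in \eqref{eq-HB} at blocklength $n$ and give a finite value $nR$ in the braces.

\subsubsection*{Step 1: Removing the balancing components}
Put $W=(U_0,w_1,w_2)$. Conditioning further on $w_{\bar\jmath}$ can only decrease the mutual informations in \eqref{eq-HB}. The chain rule then gives
\begin{align*}
I(S;U_0|Y_j)&\ge I(w_j;U_0|T_j,w_{\bar\jmath})+I(X;W|T_j),\\
I(S;U_1|U_0,Y_1)&\ge\lambda_1I(w_1;U_1|U_0,T_1,w_2)+I(x;U_1|W,T_1),
\end{align*}
and likewise for $U_2$ and $y$. Let $e_x$ and $e_w$ be the per-letter errors of Receiver 1 on $x$ and $w_1$. By the maximum entropy bound,
\begin{align*}
&\lambda_1I(w_1;U_0,U_1|T_1,w_2)+I(x;U_1|W,T_1)\\
&\qquad\ge n\lambda_1r_1+h(x|W,T_1)-\frac{np}2\log(2\pi e\alpha)-\frac n2\Big[p\log\frac{e_x}{p\alpha}+\lambda_1\log\frac{e_w}{\lambda_1\alpha}\Big].
\end{align*}
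The bracket is nonpositive by concavity, since $e_x+e_w\le(p+\lambda_1)\alpha$. The same argument applies to Receiver 2. Bounding the maximum in \eqref{eq-HB} by the average with weights $\lambda_j$, we get
\begin{equation}\label{eq-step1}
n(R-R_*)\ge\Psi+n\lambda\kappa=:\frac{\lambda\eps^2}4\tilde\Psi,
\end{equation}
where
\begin{equation}\label{eq-Psi}
\Psi=h(x|W,T_1)+h(y|W,T_2)-\lambda h(X|W,T_1)-(1-\lambda)h(X|W,T_2).
\end{equation}
These entropies are finite because $I(X;W)<\infty$. Put $\Omega=\omega_n+2\tr(aP_x)+2\tr(bP_y)$. We must show that $\tilde\Psi\ge n\Omega-O(n\alpha^{1/11})$. Since $\omega_n\le0$, we may assume that $\tilde\Psi\le O(n)$.

\subsubsection*{Step 2: Two expressions for $\Psi$}
Define
\begin{gather*}
F(A)=I(X;T_A|W),\qquad F_x(A)=I(x;T_A|y,W),\qquad F_y(A)=I(y;T_A|x,W),\\
G(A)=I(x;y|T_A,W)=I(x;y|W)+F_x(A)+F_y(A)-F(A).
\end{gather*}
The functions $F_x$ and $F_y$ depend only on the upper and the lower diagonal block of $A$, respectively. Hence $F_x(A_2)=F_x(A_0)$ and $F_y(A_1)=F_y(A_0)$. Expanding \eqref{eq-Psi} gives
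\begin{align}
\Psi&=G(A_0)+F(A_0)-(1-\lambda)F(A_1)-\lambda F(A_2)\label{eq-fine}\\
&=(1-\lambda)G(A_1)+\lambda G(A_2)-(1-\lambda)[F_x(A_1)-F_x(A_0)]-\lambda[F_y(A_2)-F_y(A_0)].\label{eq-crude}
\end{align}
We use the known derivatives of mutual information in the signal-to-noise matrix \cite{PP,RPD}. With $\Phi=\Cov(X|W,T_A)$, the random posterior covariance, and $\Delta$ symmetric, they are
\begin{equation}\label{eq-deriv}
F'(A)[\Delta]=\tfrac12\E\tr(\Delta\Phi),\qquad F''(A)[\Delta,\Delta]=-\tfrac12\E\tr(\Delta\Phi\Delta\Phi)\le0.
\end{equation}
They apply conditionally on $W$ because $X$ has moments of all orders. The corresponding formulas hold for $F_x$ and $F_y$.

We first extract two a priori bounds from \eqref{eq-crude}. Let $m_u$ and $L_u$ be the conditional mean and covariance of $y$ given $(x,W,T_{A(u)})$, and put $\mu(u)=\E|m_u|^2=n\tr P_y-\E\tr L_u$. By \eqref{eq-deriv}, $\mu'(u)=\eps\E|L_u|^2$, and
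\[
F_y(A_2)-F_y(A_0)=\frac\eps2\int_0^1\big(n\tr P_y-\mu(u)\big)du,\qquad(1-\lambda)[F_x(A_1)-F_x(A_0)]\le\frac{\lambda\eps^2}{4\alpha}n\tr(BP_x).
\]
Since $G\ge0$, \eqref{eq-crude} gives $\int_0^1\mu\le\eps\tilde\Psi/2$. Thus
\begin{equation}\label{eq-apriori}
\int_0^1\mu(u)\,du=O(\eps n),\qquad\int_0^1(1-u)\E|L_u|^2du=O(n).
\end{equation}

Next we apply Taylor's formula to $u\mapsto F(A(u))$ in \eqref{eq-fine}. Let $\Phi_u=\Cov(X|W,T_{A(u)})$ and $\xi_u=\alpha^{-1/2}\E[x|W,T_{A(u)}]$, and put
\[
\Theta(u)=\eps^{-2}\E\tr\big(A'(u)\Phi_uA'(u)\Phi_u\big)+\E[\xi_u^TB\xi_u].
\]
Since $A''(u)=(\eps^2B/\alpha)\oplus0$, we have
\[
-\frac{d^2}{du^2}F(A(u))=\frac{\eps^2}2\Big[\Theta(u)-\frac n\alpha\tr(BP_x)\Big].
\]
The path \eqref{eq-path} is curved so that both terms of $\Theta(u)$ refer to the same observation. By \eqref{eq-A}, the first-order terms cancel except in the direction $0\oplus\eps I$. We obtain the identity
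\begin{align}
\frac{\lambda\eps^2}4\tilde\Psi={}&G(A_0)+(1-\lambda)\big\{F(A_0)+F'(A_0)[A_1-A_0]-F(A_1)\big\}\nonumber\\
&+\frac{\lambda\eps}2\E\big|\E[y|W,T_{A_0}]\big|^2+\frac{\lambda\eps^2}2\int_0^1(1-u)\Theta(u)\,du.\label{eq-identity}
\end{align}
The first three terms are nonnegative, so
\begin{equation}\label{eq-average}
\tilde\Psi\ge\int_0^12(1-u)\Theta(u)\,du.
\end{equation}

\subsubsection*{Step 3: Bounding $\Theta(u)$}
Fix $u$. We only need a lower bound when $\Theta(u)<n\Omega$. In that case $\E|\xi_u|^2=O(n)$, because $B\succeq I$.

The observation $T_{A(u)}$ is equivalent to the pair
\[
Y^\circ=\sqrt{\sigma+\eps u}\;y+\frac{\eps u}{\sqrt{\sigma+\eps u}}C^Tx+Z^\circ,\qquad Y=\sqrt\alpha Hx+Z,
\]
with independent standard Gaussian noises, where $H\succ0$ is defined by
\[
\alpha H^2=\alpha I-\frac{\eps^2}{2\alpha}u(1-u)B-\frac{\eps^2u^2}{\sigma+\eps u}CC^T .
\]
Thus $\|H-I\|=O(\alpha^2)$. Put $\mc G=(W,Y^\circ)$. Then $m_u$ and $L_u$ are functions of $(\mc G,x)$. Let $L_*$ be obtained from $L_u$ by setting the eigenvalues above $\Lambda$ to zero. Then $L_*\preceq L_u$ and $\tr(L_u-L_*)\le|L_u|^2/\Lambda$. Lemma~\ref{lem-key} applies with $N=pn$, and we use its notation.

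By the law of total covariance,
\[
\Phi_u\succeq\Cov\big((x,m_u)\,|\,\mc G,Y\big)+0\oplus\hat L_*.
\]
For symmetric $\Delta$ and $M,M'\succeq0$ we have $\tr(\Delta M\Delta M')\ge0$. We may therefore expand the first term of $\Theta(u)$ and drop terms. The second block column of $A'(u)$ is $\eps\binom CI$, so
\begin{align*}
\eps^{-2}\E\tr\big(A'(u)\Phi_uA'(u)\Phi_u\big)&\ge\E|\hat L_*|^2+2\E\tr\big(\hat L_*\Cov(C^Tx+m_u|\mc G,Y)\big)\\
&\ge\E|\hat L_*|^2+2\E\tr(\Phi_xC\hat L_*C^T)-O\big(\Lambda\sqrt{n\mu(u)}\big).
\end{align*}
With $K$ and $L$ from the lemma, it follows that
\[
\Theta(u)\ge\E Q(K,L)-O\big(\Lambda\sqrt{n\mu(u)}+n\Lambda^2/k+n\Lambda(k\alpha)^{1/4}\big).
\]
By \eqref{eq-omega}, $Q(K,L)\ge n\omega_n+2\tr(aK)+2\tr(bL)$ for every realization. Moreover,
\begin{align*}
\E\tr(a\Phi_x)&=n\tr(aP_x)-\alpha\E[\xi_u^Ta\xi_u],\\
\E\tr(bL)=\E\tr(bL_*)&=n\tr(bP_y)+O\big(\mu(u)+\E|L_u|^2/\Lambda\big).
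\end{align*}
Using \eqref{eq-key2} once more, we conclude that for every $u$,
\[
\Theta(u)\ge n\Omega-O\big(\Lambda\sqrt{n\mu(u)}+\mu(u)+\E|L_u|^2/\Lambda+n\Lambda^2/k+n\Lambda(k\alpha)^{1/4}\big).
\]
Insert this in \eqref{eq-average}, and use \eqref{eq-apriori} and Jensen's inequality:
\[
\tilde\Psi/n\ge\Omega-O\big(\Lambda\sqrt\eps+1/\Lambda+\Lambda^2/k+\Lambda(k\alpha)^{1/4}\big).
\]
The choice $\Lambda=\alpha^{-1/11}$ and $k=\lceil\Lambda^3\rceil$ makes the error $O(\alpha^{1/11})$. \qed

\subsection{Proof of Direct Part}\label{sec-direct}

\noindent\textbf{Proof of Proposition~\ref{prop-inner}:} The scheme adds a rotation to the layered scheme of \cite{SW}. Covering by random rotations is a Gaussian version of Ahlswede's covering by permutations \cite{Ahl}. We may assume that the informations are finite. By continuity, we may also assume that the rate and distortion inequalities are strict.

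Write $Y_j=H_jS+Z_j$ with $Z_j$ independent of $S$. Take blocklength $\ell=mn$ and arrange the letters as the columns of arrays $\mathbf S,\mathbf Y_j,\mathbf Z_j$. Call an array, or a tuple of arrays, \emph{typical} for a Gaussian law if the empirical second moment of its $m$ consecutive blocks is close to the covariance of that law. The tolerances increase from one step of the scheme to the next and tend to zero after $m\to\infty$. We omit terms in the exponents that vanish in this limit. We use the standard joint typicality estimate: an independent Gaussian codeword is jointly typical with a given typical array with probability $e^{-mI}$, where $I$ is the corresponding (conditional) mutual information.

We need one further estimate. Let $\mathbf s$ be fixed with $\mathbf s\mathbf s^T/\ell$ close to $P$, and let $V$ be a uniformly random $\ell\times\ell$ orthogonal matrix. Then
\begin{equation}\label{eq-rotation}
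\Pr\{\mathbf sV\text{ is typical for }\tilde S\}=e^{-mJ},\qquad J=nh(S)-h(\tilde S),
\end{equation}
where $h(S)$ is the entropy of one letter. To see this, write $\mathbf S=(\mathbf S\mathbf S^T)^{1/2}\mathbf F$. The frame $\mathbf F$ is uniform and independent of $\mathbf S\mathbf S^T$, and $\mathbf sV$ has the law of $(\mathbf s\mathbf s^T)^{1/2}\mathbf F$. Consider the event that $\mathbf S\mathbf S^T/\ell$ is close to $P$. On it, $(\mathbf s\mathbf s^T)^{1/2}\mathbf F$ differs from $\mathbf S$ by a left factor close to $I$. This event is independent of $\mathbf F$ and has probability tending to one. It also contains the event that $\mathbf S$ is typical for $\tilde S$, because $\tau(\tilde\Sigma)=P$. So, up to a change of tolerance, the probability in \eqref{eq-rotation} has the same exponent as $\Pr\{\mathbf S\text{ is typical for }\tilde S\}$. By Cram\'er's theorem this exponent is $D(N(0,\tilde\Sigma)\|N(0,P\otimes I_n))$, which equals $J$ since $\tau(\tilde\Sigma)=P$. The same argument applies to $\mathbf Y_j$, with exponent $J_j=nh(Y_j)-h(\tilde Y_j)$.

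\subsubsection*{Codebook Generation}
Draw $e^{mJ}$ independent uniform orthogonal matrices $V_i$ and $e^{mI(\tilde S;U_0)}$ codewords $\mathbf u_0$. For each $\mathbf u_0$ and each $j$, draw $e^{mI(\tilde S;U_j|U_0)}$ codewords $\mathbf u_j$ from the conditional law of $U_j$ given $U_0$.

\subsubsection*{Encoding}
The encoder finds $i$ such that $\mathbf SV_i$ is typical for $\tilde S$. It then finds $\mathbf u_0$, and for each $j$ a codeword $\mathbf u_j$, such that $(\mathbf SV_i,\mathbf u_0,\mathbf u_j)$ is typical. With high probability all searches succeed.

Receiver $j$ is sent a random hash of the index of $\mathbf u_j$ at rate $I_j$. This hash goes on the private link, with any excess on the common link. The remaining rate of each link carries an independent random hash of the pair $(i,\mathbf u_0)$. By the rate conditions, $R_0'=R_0-\sum_j(I_j-R_j)_+$ is nonnegative, and Receiver $j$ gets hashes of this pair at total rate $R_0'+(R_j-I_j)_+>I_{0,j}$.

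\subsubsection*{Decoding}
The array $\mathbf Z_jV_i$ has the law of $\mathbf Z_j$ and is independent of the source and the codebooks. Hence $(\mathbf SV_i,\mathbf u_0,\mathbf u_j,\mathbf Y_jV_i)$ is typical with high probability.

Receiver $j$ lists all pairs $(i',\mathbf u_0')$ for which $(\mathbf Y_jV_{i'},\mathbf u_0')$ is typical. The codebooks are independent of $\mathbf Y_j$. So, when $\mathbf Y_j\mathbf Y_j^T/\ell$ is close to its mean, the expected size of the list is
\[
\exp\big(m[J-J_j+I(\tilde S;U_0)-I(\tilde Y_j;U_0)]\big)=e^{\ell I_{0,j}},
\]
because $J-J_j=nh(S|Y_j)-h(\tilde S|\tilde Y_j)$. By Markov's inequality, the hashes identify the true pair with high probability. In the same way, the list of candidates for $\mathbf u_j$ has expected size $e^{\ell I_j}$, and the second hash identifies $\mathbf u_j$.

The receiver applies the linear estimator of $\tilde S_j$ to each block and undoes the rotation. Typicality gives the required distortion. Projecting the estimate onto the ball of squared radius $2\ell\tr P$ makes the contribution of all failure events vanish. \qed

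\medskip
We now prove the second part of Theorem~\ref{th-weak}. In Proposition~\ref{prop-inner}, let $\tilde X=(\tilde x,\tilde y)$ have covariance $K\oplus L$, and let the $\tilde w_j$ be independent of it with their original law. Choose the auxiliaries as follows.
\begin{itemize}
\item $U_0$ consists of the $\tilde w_j$ plus independent noises, chosen to leave error $\lambda_j\alpha$ per letter. This description of $\tilde w_j$ costs $r_j$ at Receiver $j$. Its noise variance is at least $\alpha^2$, so it costs at most $\alpha^8$ at the other receiver.
\item $U_1$ is $\tilde x$ plus Gaussian noise with $\Cov(\tilde x|U_1,\tilde T_1)=\alpha I$, and $U_2$ is defined in the same way from $\tilde y$ and $\tilde T_2$. This is possible because $\Cov(\tilde X|\tilde T_j)\succeq(\frac1{2\alpha}+\|A_j\|)^{-1}I\succ\alpha I$.
\end{itemize}
The distortion constraints hold, and
\[
\lambda_1I_{0,1}+\lambda_2I_{0,2}+I_1+I_2=R_*+\frac{\lambda\eps^2}{4n}\tilde\Psi+O(\alpha^8),
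\]
where $\tilde\Psi$ is given by \eqref{eq-step1} and \eqref{eq-Psi} with $X$ replaced by $\tilde X$ and $W$ constant. Also $I_{0,1}-I_{0,2}=r_1-r_2-s+O(\alpha^8)$. Here $s$ is a signed sum of the four per-letter informations $\frac1nI(X;T_j)$ and $\frac1nI(\tilde X;\tilde T_j)$. So $s=O(\alpha)$, and $s$ does not depend on $r_1,r_2$.

Identity \eqref{eq-identity} holds for $\tilde X$, since it uses the law of $X$ only through the time averages $P_x$ and $P_y$. Its first term is now zero, its second is $O(\lambda^2\eps^2n)$, and its third is $O(\lambda\eps\sigma n)$. In operator norm,
\[
\Phi_u=K\oplus L+O(\alpha),\qquad\E\xi_u\xi_u^T=K^2+O(\alpha),\qquad\eps^{-1}A'(u)=\begin{pmatrix}0&C\\C^T&I\end{pmatrix}+O(\alpha^2).
\]
Hence $\Theta(u)=Q(K,L)+O(\alpha n)$ and $\tilde\Psi=Q(K,L)+O(\alpha n)$. Finally, $\max_jI_{0,j}$ exceeds the weighted average by at most $|I_{0,1}-I_{0,2}|$, and $\lambda\eps^2=\alpha^7$. The stated bound follows. \qed

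\section{Proof of Theorem~\ref{th-main}}\label{sec-proof-main}

\subsection{From Games to Projections}

A \emph{synchronous game} has a finite question set $\mc Q$, a finite answer set for each question, a rational distribution $\pi$ on pairs of questions, and a rule that accepts or rejects each pair of answers to each pair of questions. Different answers to the same question are rejected. A \emph{strategy} consists of orthogonal projections $\Pi_{q,i}$ on some $\mathbb C^n$ with $\sum_i\Pi_{q,i}=I$ for each $q$. On questions $(q,q')$ it gives the answers $(i,i')$ with probability $\tau(\Pi_{q,i}\Pi_{q',i'})$. We use $\mathrm{MIP}^*=\mathrm{RE}$ in the following form.

\begin{theorem}[{\cite{MIP}; see also \cite[Theorem 1.1]{BCV}}]\label{th-MIP}
There is an algorithm that maps each Turing machine to a synchronous game with the following properties. If the machine halts, some strategy is accepted with probability one. Otherwise every strategy is rejected with probability at least $\frac12$.
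\end{theorem}

For a graph with vertices $1,\dots,p$, edge set $\mc E$ and weights $s_v=\pm\frac12$, put
\begin{equation}\label{eq-theta}
\theta_n=\min\Big\{\sum_{vw\in\mc E}\tau(\Pi_v\Pi_w)-\sum_vs_v\tau(\Pi_v)\Big\},
\end{equation}
where the minimum is over real $n\times n$ orthogonal projections $\Pi_v$. The next lemma uses the usual graph of a game \cite{MRV} and a standard rounding of almost orthogonal projections \cite{KPS}. We include the proof because we need a computable gap.

\begin{lemma}\label{lem-game}
From a Turing machine one can compute a weighted graph and rationals $\theta_*$ and $g_0>0$ such that $\theta_n\ge\theta_*$ for all $n$, and the following holds. If the machine halts, then $\theta_n=\theta_*$ for some $n$. Otherwise $\theta_n\ge\theta_*+g_0$ for all $n$.
\end{lemma}

\noindent\textbf{Proof:} Take the game of Theorem~\ref{th-MIP}. The vertices are the question--answer pairs $(q,i)$. Join distinct vertices that have the same question. Join vertices with different questions if, in one of the two orders, the questions have positive probability and the answers are rejected. Call this second set of edges $\mc E'$. Put $s_{q,i}=-\frac12$ if $\pi(q,q)>0$ and the answers $(i,i)$ to $(q,q)$ are rejected, and $s_{q,i}=\frac12$ otherwise. Let $\theta_*=-|\mc Q|/2$ and $G_q=\sum_i\Pi_{q,i}$. The objective in \eqref{eq-theta}, minus $\theta_*$, equals
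\begin{equation}\label{eq-sos}
\tfrac12\sum_q\tau\big((G_q-I)^2\big)+\sum_{vw\in\mc E'}\tau(\Pi_v\Pi_w)+\sum_{v:\,s_v<0}\tau(\Pi_v).
\end{equation}
Every term is nonnegative. A perfect strategy, regarded as acting on $\mathbb R^{2n}$, makes every term zero.

Conversely, suppose that \eqref{eq-sos} is at most $\delta\le1$. Write $\|M\|_\tau=\tau(M^TM)^{1/2}$. Fix $q$, omit it from the notation, and number its answers $1,2,\dots$. Then
\[
\sum_{i\ne i'}\|\Pi_i\Pi_{i'}\|_\tau^2=\tau(G^2-G)=O(\sqrt\delta).
\]
Let $M=\sum_ii\,\Pi_i$. Assign each eigenvalue of $M$ to a nearest answer, and let $\hat\Pi_i$ be the spectral projection for the eigenvalues assigned to $i$. These projections sum to $I$, and
\[
\|(I-\hat\Pi_i)\Pi_i\|_\tau\le2\|(M-iI)\Pi_i\|_\tau=O(\delta^{1/4}).
\]
Since
\[
\hat\Pi_i-\Pi_i=\hat\Pi_i(I-G)+\sum_{i'\ne i}\hat\Pi_i(I-\hat\Pi_{i'})\Pi_{i'}-(I-\hat\Pi_i)\Pi_i,
\]
we get $\|\hat\Pi_i-\Pi_i\|_\tau=O(\delta^{1/4})$. So the strategy $\hat\Pi$ is rejected with probability $O(\delta^{1/4})$. The constant is computable from the game, and this gives $g_0$. \qed

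\subsection{From Projections to the Quadratic Program}

\begin{lemma}\label{lem-quad}
Let a weighted graph have adjacency matrix $J$, and let $\eta$ be the reciprocal of a large integer. Put
\begin{gather*}
C=\diag(\eta^{-2v})_{v=1}^p,\qquad B=\tfrac49C^4,\qquad h=\diag\Big(\frac{\deg v+s_v}3\Big)_{v=1}^p,\\
a=\tfrac23C(I+\eta^2h)C,\qquad b=I+\eta J.
\end{gather*}
Then, for every $n$,
\[
\omega_n=-p-2\eta^2|\mc E|+\tfrac23\eta^2\theta_n+O(\eta^3).
\]
Moreover, some $K,L\succeq0$ of operator norm at most $2$ attain this value in \eqref{eq-omega} up to $O(\eta^3)$. The constants, and the required smallness of $\eta$, are computable from the graph and do not depend on $n$.
\end{lemma}

\noindent\textbf{Proof:} Put $K'=\frac23CKC$. The objective in \eqref{eq-omega} becomes
\begin{equation}\label{eq-rescaled}
\sum_{v,w}\eta^{4(w-v)}|K'_{vw}|^2+3\tr(K'L)+|L|^2-2\tr\big((I+\eta^2h)K'\big)-2\tr(bL).
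\end{equation}

\emph{Lower bound.} Split $K'=K_{\mathrm d}+K_{\mathrm o}$ into its diagonal and off-diagonal blocks, so that $K_{\mathrm d}\succeq0$. The first sum in \eqref{eq-rescaled} is at least $|K_{\mathrm d}|^2+\frac12\eta^{-4}|K_{\mathrm o}|^2$, and $\frac12\eta^{-4}|K_{\mathrm o}|^2+3\tr(K_{\mathrm o}L)\ge-\frac92\eta^4|L|^2$. Put $M=b-\frac32K_{\mathrm d}$, and note that $|M_+|\le|b|=O(\sqrt n)$. Minimizing over $L\succeq0$ shows that \eqref{eq-rescaled} is at least
\begin{equation}\label{eq-f}
|K_{\mathrm d}|^2-2\tr\big((I+\eta^2h)K_{\mathrm d}\big)-|M_+|^2-O(\eta^4n).
\end{equation}

Let $\Pi=\bigoplus_v\Pi_v$ be the spectral projection of $K_{\mathrm d}$ for $[\frac34,\infty)$. Put $\bar\Pi=I-\Pi$, $\Delta=K_{\mathrm d}-\Pi$ and $Z=\Pi J\bar\Pi$. Relative to $(\Pi,\bar\Pi)$, the blocks of $M$ are
\[
M_{11}=-\tfrac12\Pi-\tfrac32\Pi\Delta+\eta\Pi J\Pi,\qquad M_{12}=\eta Z,\qquad M_{22}=\bar\Pi-\tfrac32\bar\Pi\Delta+\eta\bar\Pi J\bar\Pi .
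\]
If $\eta\|J\|\le\frac18$ then $M_{11}\preceq0$, so
\[
G=-(\Pi-\tfrac23\eta Z)^TM_{11}(\Pi-\tfrac23\eta Z)\succeq0.
\]
Therefore $|M_+|\le|M+G|$. The first diagonal block of $M+G$ vanishes, and
\begin{align*}
|M+G|^2&=2\eta^2\big|(I+\tfrac23M_{11})Z\big|^2+\big|M_{22}-\tfrac49\eta^2Z^TM_{11}Z\big|^2\\
&=|M_{22}|^2+\big(\tfrac89+\tfrac49\big)\eta^2|Z|^2+O\big(\eta^2\sqrt n|\Delta|+\eta^2|\Delta|^2+\eta^3n\big).
\end{align*}
The diagonal blocks of $J$ are zero, so $|M_{22}|^2=|\bar\Pi(I-\frac32K_{\mathrm d})|^2+\eta^2|\bar\Pi J\bar\Pi|^2$.

Consider an eigenvalue $t$ of $K_{\mathrm d}$. If $t\ge\frac34$, we use $t^2-2t=-1+(t-1)^2$. If $0\le t<\frac34$, then
\[
t^2-2t-(1-\tfrac32t)^2=-1+t-\tfrac54t^2\ge-1+t^2/16.
\]
Summing over the eigenvalues gives
\[
|K_{\mathrm d}|^2-2\tr K_{\mathrm d}-|\bar\Pi(I-\tfrac32K_{\mathrm d})|^2\ge-pn+|\Delta|^2/16.
\]
For small $\eta$, the last term absorbs all errors that involve $\Delta$, including $2\eta^2\tr(h\Delta)$, at a cost of $O(\eta^4n)$. So \eqref{eq-f} is at least
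\begin{equation}\label{eq-value}
-pn-\eta^2\Big[2\tr(h\Pi)+|\bar\Pi J\bar\Pi|^2+\tfrac43|\Pi J\bar\Pi|^2\Big]-O(\eta^3n).
\end{equation}
An edge $vw$ contributes $n\big[2-\frac23\tau(\Pi_v+\Pi_w+\Pi_v\Pi_w)\big]$ to the last two terms of the bracket. By the choice of $h$, the bracket equals $2n|\mc E|$ minus $\frac23n$ times the objective in \eqref{eq-theta}. This proves the lower bound.

\emph{Upper bound.} Let $\Pi=\bigoplus_v\Pi_v$ attain $\theta_n$. Take $K'=\Pi$, so that $\Delta=0$, and
\[
L=(\bar\Pi+\tfrac23\eta Z)\,M_{22}\,(\bar\Pi+\tfrac23\eta Z)^T\succeq0 .
\]
Then $2\tr(ML)-|L|^2=|M_{22}|^2+(\frac83-\frac49-\frac89)\eta^2|Z|^2+O(\eta^3n)$. Hence \eqref{eq-rescaled} equals \eqref{eq-value} up to $O(\eta^3n)$. For small $\eta$ we have $\|K\|,\|L\|\le2$. \qed

\subsection{Completion of the Proof}

Given a Turing machine, apply Lemma~\ref{lem-game}, and then Lemma~\ref{lem-quad} with $\eta$ small enough. We obtain rational $B\succeq I$, $C,a,b$ and rationals $\omega_*$ and $g>0$ with the following properties.
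\begin{itemize}
\item If the machine halts, then for some $n$ there are $0\preceq K,L\preceq2I$ at which the objective of \eqref{eq-omega} is at most $n\omega_*$.
\item Otherwise $\omega_n\ge\omega_*+5g$ for all $n$.
\end{itemize}

We do not know $\tau(K)$, $\tau(L)$ or $s$ in advance, so we try finitely many values. For a small rational $\delta\le\frac13$, compute a finite set $\mc P$ of rational positive definite matrices of norm at most $3$, such that every $0\preceq P_0\preceq2I$ has some $P_1\in\mc P$ with $\delta I\preceq P_1-P_0\preceq3\delta I$. In the halting case, choose such $P_x,P_y\in\mc P$ for $\tau(K)$ and $\tau(L)$, and replace $K$ and $L$ by
\[
K+(P_x-\tau(K))\otimes I_n\qquad\text{and}\qquad L+(P_y-\tau(L))\otimes I_n .
\]
The new matrices lie between $\delta I$ and $3I$ and have time averages $P_x$ and $P_y$. For a computably small $\delta$, independent of $n$, the objective changes by at most $ng$.

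Next choose a rational $\alpha\le\min\{\alpha_0,\delta/2\}$ with $c\alpha^{1/11}\le g$. Choose a finite set of pairs $(r_1,r_2)$, with $e^{2r_j}$ rational, whose differences $r_1-r_2$ come within $g\lambda\eps^2/4$ of every point of $[-1,1]$. Letting $P_x,P_y$ range over $\mc P$ and $(r_1,r_2)$ over this set, we obtain a computable finite list of rational instances \eqref{eq-instance}. In each of them $S_1$ and $S_2$ are independent. By Theorem~\ref{th-weak} and \eqref{eq-multi}:
\begin{itemize}
\item If the machine halts, then $\mc N(\RHB)\le\omega_*+3g$ for some instance on the list.
\item Otherwise $\mc N(\RHB)\ge\omega_*+4g$ for every instance on the list.
\end{itemize}

For each instance, $\mc N$ is an increasing affine function with computable coefficients. An enumeration of lower bounds converging to $\RHB$ would therefore certify, in finite time, every machine that does not halt. This is impossible, which proves part 2). In particular, no algorithm computes $\RHB$ to arbitrary prescribed accuracy.

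For part 1), take $m$ independent copies of an instance, with distortion levels $mD_j$. A code of blocklength $n$ for the copies is a code of blocklength $mn$ for the original instance. Conversely, a code for the original instance can be applied to each copy. So the new instance has dimension $md$ and Heegard--Berger function $m\RHB$. An algorithm with error $e(\cdot)$ would then give $\RHB$ to within $e(md)/m$, which is computable and tends to zero. This contradicts the previous paragraph.

For part 3), fix $k$. Whether $\theta_k=\theta_*$ is a first-order question about the real field, so it is decidable by Tarski's theorem. Equality implies that the machine halts. Since halting is undecidable, some halting machine has $\theta_k>\theta_*$. Repeat the construction for this machine, with a positive rational below $\theta_k-\theta_*$ in place of $g_0$. Then $\omega_k\ge\omega_*+5g$, and the first part of Theorem~\ref{th-weak} gives $\mc N(R^{(k)})\ge\omega_*+4g$ on the whole list. The second part still gives $\mc N(\RHB)\le\omega_*+3g$ for some instance on the list. For that instance $\RHB<R^{(k)}$. \qed

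\section{Proof of Theorem~\ref{th-gap}}\label{sec-proof-gap}

\subsection{Proof of Converse Part}

Given a code, let $\Delta_j=\tau\big(\E\Cov(S^n|M_0,M_j,Y_j^n)\big)$. Then $\Delta_j\preceq\Sigma_j$ and the trace constraint holds. The maximum entropy bound gives $n(R_0+R_j)\ge I(S^n;M_0,M_j|Y_j^n)\ge n\rho_j$. In particular $\Delta_j\succ0$.

For the sum rate, take $j=1$; the other case is symmetric. The observation $Y_1$ has signal-to-noise matrix $A=\Sigma_1^{-1}-P^{-1}$, and $0\preceq A\preceq\Delta_1^{-1}$. Let $T=(\Delta_1^{-1}-A)^{1/2}S+Z$, with independent standard Gaussian noise $Z$. Then $(Y_1,T)$ is equivalent to observing $S$ in noise of covariance $\Delta_1$. The performance of the code depends only on the laws of $(S,Y_1)$ and $(S,Y_2)$, so we may take $Y_2$ conditionally independent of $(Y_1,T)$ given $S$. With $M=(M_0,M_1,M_2)$,
\[
n(R_0+R_1+R_2)\ge H(M|Y_1^n)\ge I(T^n;M_0,M_1|Y_1^n)+I(S^n;M_0,M_2|T^n,Y_1^n,Y_2^n).
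\]
The first term equals $I(T^n;S^n|Y_1^n)-I(T^n;S^n|M_0,M_1,Y_1^n)$. It is therefore at least
\[
\frac n2\log\det\big(\Sigma_1(P^{-1}+\Delta_1^{-1})\big)-\frac n2\log\det\big(I+\Delta_1(\Delta_1^{-1}-A)\big)\ge n(\rho_1-\gamma).
\]
For the second term, combine $\E[S^n|M_0,M_2,Y_2^n]$ linearly with the observation of noise covariance $\Delta_1$. The time-averaged error covariance is $(\Delta_1^{-1}+\Delta_2^{-1})^{-1}$. So this term is at least
\[
\frac n2\log\frac{\det(\Delta_1^{-1}+\Delta_2^{-1})}{\det(\Delta_1^{-1}+\Sigma_2^{-1})}=n\rho_2-\frac n2\log\frac{\det(\Sigma_2+\Delta_1)}{\det(\Delta_1+\Delta_2)}.
\]
Thus $(R_0+\gamma,R_1,R_2)\in\mc O$. The set $\mc O$ is closed, because bounded rates confine the $\Delta_j$ to a compact set of positive definite matrices. This proves the first inclusion.

\subsection{Proof of Direct Part}

Use Proposition~\ref{prop-inner} with $n=1$, $U_j=S+N_j$ and $U_0=S+N_1+N_2$, where the $N_j\sim N(0,\Delta_j)$ are independent. The distortion constraints hold. For each $j$, $U_0$ is a degraded version of $U_j$. Since $\Delta_j\preceq\Sigma_j$,
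\begin{align*}
I_{0,j}+I_j&=I(S;U_j|Y_j)=\tfrac12\log\frac{\det(\Sigma_j+\Delta_j)}{\det\Delta_j}\le\rho_j+\gamma,\\
I_{0,\bar\jmath}&=\tfrac12\log\frac{\det(\Sigma_{\bar\jmath}+\Delta_1+\Delta_2)}{\det(\Delta_1+\Delta_2)}\ge\tfrac12\log\frac{\det(\Sigma_{\bar\jmath}+\Delta_j)}{\det(\Delta_1+\Delta_2)}.
\end{align*}
Hence $I_{0,j}+I_1+I_2\le\rho_1+\rho_2+2\gamma-I_{0,\bar\jmath}$, and comparison with \eqref{eq-O} gives the second inclusion.

Finally, let $\bar R=\min\{R_0:(R_0,0,0)\in\mc O\}$. The inclusions give $\bar R-\gamma\le\RHB\le\bar R+2\gamma$, so $\bar R+\gamma/2$ is within $3d/4$ bits of $\RHB$. For a rational instance, $e^{2\bar R}$ is the value of a semialgebraic optimization problem with rational data. By Tarski's theorem it can be computed to any accuracy. \qed

\end{document}
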